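\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\DeclareMathOperator{\cro}{cr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\newcommand{\eop}{\hfill$\square$}

\title{Sharper bounds for topological designs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N(k,g)$ be the largest number of pairwise non-isotopic essential simple closed curves on a closed
orientable surface of genus $g$, any two of which meet at most $k$ times. We prove that
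$4g^2-3\le N(1,g)\le 9g^2-g-1$ for $g\ge 3$. The best earlier bounds had leading coefficients $1$ and $8064$.
The exact coefficient remains open.

We also prove Greene's conjecture that $N(k,g)$ has order $g^{k+1}$ for every fixed $k$. This upper bound
extends to surfaces with boundary components.
\end{abstract}

\section{Introduction}
A \emph{$k$-system} on an orientable surface is a set of essential, non-peripheral, pairwise non-isotopic
simple closed curves, any two of which meet at most $k$ times. Such systems were introduced by Juvan,
Malni\v{c} and Mohar \cite{JMM}. Malestein, Rivin and Theran \cite{MRT} studied them as a topological
counterpart of combinatorial designs. Write $N(k,g,n)$ for the maximum size of a $k$-system in genus $g$
with $n$ boundary components, and put $N(k,g)=N(k,g,0)$.

\begin{question}
For fixed $k$, how does $N(k,g)$ grow with $g$? In particular, what is $N(1,g)$?
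\end{question}

The case $k=1$ is due to Farb and Leininger. The earlier results closest to ours are the following, where
$\chi$ is the Euler characteristic.
\begin{itemize}
\item $N(1,2)=12$, and $g^2+\frac52 g\le N(1,g)\le (g-1)(2^{2g}-1)$ for $g\ge 4$ \cite{MRT}. We know of no
earlier lower bound with a larger leading coefficient.
\item $N(1,3)\ge 33$, by an example of Leininger and Przytycki that is described by Zhai \cite{Zh}.
\item Przytycki \cite{Pr} showed that the largest $k$-system of \emph{arcs} has size of order $|\chi|^{k+1}$,
and deduced $N(1,g)=O(g^3)$. This was improved in \cite{ABG}, and then to $O(g^2\log g)$ by Greene \cite{Gr1}.
\item Greene \cite{Gr2} proved $N(k,g)=O_k(g^{k+1}\log g)$, constructed $k$-systems of size
$\Omega_k(g^{k+1})$, and conjectured that the logarithm can be removed.
\item Aougab and Gaster \cite{AG} removed it for $k=1$. Their bound is $2016|\chi|^2+338|\chi|$, which is
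about $8064g^2$. They expect their strategy to extend to all $k$, and leave this to later work.
\end{itemize}

\subsection{Results and techniques}
For $k=1$ we bring the two bounds within a factor of $9/4$ asymptotically.

\begin{theorem}\label{thm:one}
For all $g\ge 3$,
\[
4g^2-3\le N(1,g)\le 9g^2-g-1 .
\]
\end{theorem}

The upper bound is a signature count. In a $1$-system, the entrywise product of the algebraic intersection
matrix and the matrix of Wolpert's cosine formula \cite{Wo,Go} has at most one term in each entry. For a
degenerating hyperbolic structure, this product is a constant matrix plus an infinitesimal one, and the
latter is definite on a subspace of small codimension. A trace formula controls the constant matrix. The
argument does not pass through arcs.

The lower bound comes from half great circles on a sphere with handles attached at antipodal points. For
$g=3$ it recovers the number $33$. We do not determine $N(1,g)$, or even its leading coefficient.

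\paragraph{More intersections}
For general $k$ we find the order of growth.

\begin{theorem}\label{thm:k}
Let $k\ge 1$. A $k$-system on an orientable surface of finite type with $\chi<0$ has at most
$k\,(48|\chi|)^{k+1}$ curves.
\end{theorem}

Together with Greene's construction, this gives $N(k,g)=\Theta_k(g^{k+1})$, which is Conjecture~1 of \cite{Gr2}.

The proof codes curves by words in a ribbon graph, and uses linear algebra to bound the number of curves by
the number of words that extend in all four possible ways. These are the strong bispecial factors of
combinatorics on words \cite{Ca}, and the linear algebra follows the pattern of Frankl and Pach \cite{FP}.
The induction that counts the words (Lemma~\ref{lem:arcs}) is a combinatorial version of Przytycki's argument
for arcs \cite{Pr}. A maximal set of disjoint curves from the system plays a part, as it does in \cite{Pr,AG}.

\paragraph{Surfaces with boundary components}
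By \cite[Theorem 1.2]{MRT}, $N(1,g,n)\le N(1,g)+(2g+1)n$ for $g\ge 2$. So Theorem~\ref{thm:one} gives
$N(1,g,n)\le 9g^2-g-1+(2g+1)n$ for $g\ge3$.

\section{Curves as words}\label{sec:words}
In this section $S$ is an orientable surface with at least one puncture and $\chi(S)=-\nu<0$. Fix an ideal
triangulation of $S$. Its dual graph $\Theta$ is a trivalent spine with $2\nu$ vertices and $6\nu$ directed
edges. The universal cover $T$ of $\Theta$ is a tree in the oriented plane. The group $\pi=\pi_1(S)$ acts
freely on $T$, so no element of $\pi$ reverses a segment. A bar denotes reversal of direction.

\subsection{Paths and crossings}
A \emph{path} is a finite directed edge path in $T$, without backtracking and with at least one edge. A
\emph{line} is a bi-infinite one. A \emph{word} $w$ is a $\pi$-orbit of paths, which are its \emph{lifts},
and $|w|$ is its number of edges.

An essential simple closed curve $\gamma$ is represented by a unique cyclically reduced closed edge path in
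$\Theta$, whose length we denote by $|\gamma|$. Its lifts are lines, and the stabilizer of each is generated
by a translation through $|\gamma|$. A word \emph{occurs} in $\gamma$ if one of its lifts lies on a lift of
$\gamma$, in either direction.

We use three ordered symbols $\sL<\sO<\sR$, meaning ``turn left'', ``stop'' and ``turn right''. Suppose a
path or line $P$ contains the directed edge $e$ or its reverse. Let $P(e)$ be the sequence of symbols read by
following $P$ from $e$, in the direction of $e$. We compare such sequences lexicographically. We say that $P$
and $Q$ \emph{cross} if they share an edge $e$ and, possibly after exchanging $P$ and $Q$,
\[
P(e)<Q(e)\qquad\text{and}\qquad P(\bar e)<Q(\bar e).
\]
They \emph{weakly cross} if the same holds with $\le$.

These conditions do not depend on $e$, because they are decided at the two ends of the \emph{overlap}
$P\cap Q$. Looking outward from an end of the overlap, each of $P$ and $Q$ shows one symbol, and the two
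symbols differ unless both are $\sO$. Crossing means that the same one of $P,Q$ shows the smaller symbol at
both ends.

Two lines cross exactly when their ends are linked. Hence, as is standard \cite{CL}, two lifts of a simple
closed curve never cross, and the geometric intersection number $i(\gamma,\delta)$ is the number of
$\pi$-orbits of crossing pairs consisting of a lift of $\gamma$ and a lift of $\delta$.

For words, let $\cro(w,w')$ be the number of lifts of $w'$ that cross a fixed lift of $w$. Call $w$
\emph{simple} if $\cro(w,w)=0$. For $a,b\in\{\sL,\sR\}$, let $awb$ be the word obtained from $w$ by adding an
edge with turn $a$ at the initial end and an edge with turn $b$ at the terminal end. Both turns are read
looking outward. The one-sided extensions are $aw$ and $wb$.

\subsection{Counting occurrences}
Let $X$ be a $k$-system on $S$, and orient its curves. Let $c=(c_\gamma)_{\gamma\in X}$ be a vector with
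entries in a field containing $\R$. Give a directed lift $\ell$ of $\gamma$ the weight $c(\ell)=c_\gamma$ if
its direction agrees with that of $\gamma$, and $c(\ell)=-c_\gamma$ otherwise. Let $\mu_c(w)$ be the total
weight of the directed lifts that run forward through a fixed lift of $w$. Then $\mu_c(\bar w)=-\mu_c(w)$, and
\begin{equation}\label{eq:marg}
\mu_c(w)=\mu_c(w\sL)+\mu_c(w\sR)=\mu_c(\sL w)+\mu_c(\sR w).
\end{equation}

A word of length at least $|\gamma|$ cannot be read along $\gamma$ in both directions, since no non-trivial
element of a free group is conjugate to its inverse. A long enough word that occurs in $\gamma$ occurs in no
other curve of $X$. So $\mu_c$ vanishes identically only if $c=0$. Put
\[
W=\{c\in\R^X:\ \mu_c(w)=0\text{ whenever }|w|\le 2\}.
\]

\begin{lemma}\label{lem:W}
The subspace $W$ has codimension at most $3\nu+1$, and every $c\in W$ satisfies $\sum c_\gamma[\gamma]=0$ in
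$\HH_1(S;\R)$.
\end{lemma}
\begin{proof}
The values of $\mu_c$ on single edges form the $1$-cycle $\sum c_\gamma\gamma$ in $\Theta$. It vanishes under
$\nu+1$ linear conditions. When it does, \eqref{eq:marg} and antisymmetry show that the three left turns at a
vertex have equal values, and that the right turns have the opposite value. One further condition at each of
the $2\nu$ vertices therefore puts $c$ in $W$.
\end{proof}

\section{Upper bounds from words}\label{sec:k}
We keep the notation of Section~\ref{sec:words}, with $k\ge1$. Theorem~\ref{thm:k} will follow from this
special case.

\begin{prop}\label{prop:marked}
Let $X$ be a $k$-system on $S$. Suppose that each $\gamma\in X$ traverses some edge of $\Theta$ at least once,
and at least as often as any other curve of $X$ does. Then
\[
|X|\le 3\nu+1+36\nu^2(19\nu)^{k-1}.
\]
\end{prop}

\subsection{Systems of simple words}
Let $w\ne w'$ be words with the same last edge, and take lifts $P,Q$ with the same last edge $e$. We call these
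lifts \emph{aligned}, and write $w\prec w'$ if $P(\bar e)<Q(\bar e)$. Either $w\prec w'$ or $w'\prec w$.
Aligned lifts weakly cross, but do not cross.

\begin{lemma}\label{lem:end}
Let $w\prec w'$ be simple, and let $P,Q$ be lifts of $w,w'$ that weakly cross. Let $v$ be an end of their
overlap at which exactly one of them stops. If $v$ is the terminal vertex of $P$, then $Q$ shows $\sR$ at $v$.
If $v$ is the terminal vertex of $Q$, then $P$ shows $\sL$ at $v$.
\end{lemma}
\begin{proof}
Let $e$ be the last edge of $P$, and suppose that $Q$ shows $\sL$ at its head. Then $Q(e)<P(e)$, so
$Q(\bar e)\le P(\bar e)$. Let $Q_0$ be the lift of $w'$ aligned with $P$. Then $Q(e)<Q_0(e)$ and
$Q(\bar e)\le P(\bar e)<Q_0(\bar e)$. So $Q$ crosses $Q_0$, although $w'$ is simple. The second statement is
symmetric.
\end{proof}

Thus, if we continue $w$ to the left and $w'$ to the right, no crossing is lost and the aligned lifts come to
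cross. We also need the following observation.

\begin{lemma}\label{lem:self}
If two lifts of one word cross, then at most one end of their overlap is a terminal vertex of either lift, and
at most one end is an initial vertex of either lift.
\end{lemma}
\begin{proof}
If both ends were terminal, or both initial, the element of $\pi$ taking one lift to the other would reverse
the overlap.
\end{proof}

\begin{lemma}\label{lem:arcs}
Let $j\ge -1$. Let $Y$ be a finite set of simple words with the same first edge, such that $\cro(y,y')\le j$
for distinct $y,y'\in Y$. Then $|Y|\le(19\nu)^{j+1}$.
\end{lemma}
\begin{proof}
For $j=-1$ the hypothesis says that $|Y|\le 1$. We proceed by induction on $j$.

Encode each element of $Y$ by its sequence of symbols after the first edge, which ends in $\sO$. These
sequences are the leaves of a rooted tree whose other nodes are the prefixes of words in $Y$. Hence $|Y|-1$ is
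at most the number of triples $(w,a,b)$, with $a<b$, for which $Y$ contains words $y_a(w)$ and $y_b(w)$ that
begin with $w$ and then show $a$ and $b$ respectively. Note that $a\le\sO\le b$.

Fix $a$, $b$ and the last edge of $w$. There are $18\nu$ choices. Let $Y'$ be the resulting set of words $w$.

Each $w\in Y'$ is simple. Indeed, by Lemma~\ref{lem:self}, a crossing of two lifts of $w$ involves a terminal
$\sO$ in at most one comparison. That comparison is preserved when $\sO$ is replaced by one of $a,b$. So
$y_a(w)$ or $y_b(w)$ would fail to be simple.

Now let $w\prec w'$ belong to $Y'$. By Lemma~\ref{lem:end}, each crossing pair of lifts of $w,w'$ extends to a
crossing pair of lifts of $y_a(w),y_b(w')$. So does the aligned pair. It follows that $y_a(w)\ne y_b(w')$ and
$\cro(w,w')\le j-1$.

The induction hypothesis applies to the reverses of the words in $Y'$. Therefore
$|Y|\le 1+18\nu(19\nu)^{j}\le(19\nu)^{j+1}$.
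\end{proof}

\subsection{Strong words}
Call a word $u$ \emph{strong} if each of the four words $aub$, with $a,b\in\{\sL,\sR\}$, occurs in some curve
$\gamma\in X$ with $|\gamma|\ge|u|$. The condition on lengths will keep us from counting an intersection point
twice.

\begin{lemma}\label{lem:strong}
A $k$-system on $S$ has at most $36\nu^2(19\nu)^{k-1}$ strong words.
\end{lemma}
\begin{proof}
A strong word $u$ is simple. Otherwise Lemma~\ref{lem:self} lets us choose $a$ and $b$ so that a crossing of
two lifts of $u$ survives in any curve in which $aub$ occurs.

There are $36\nu^2$ choices of a first and a last edge. By Lemma~\ref{lem:arcs}, it is enough to prove
$\cro(u,u')\le k-2$ when $u\neq u'$ are strong and have the same first edge and the same last edge.

Assume $u\prec u'$. Put $(a,a')=(\sL,\sR)$ if $\bar u\prec\bar u'$, and $(a,a')=(\sR,\sL)$ otherwise. Fix
occurrences of $au\sL$ and $a'u'\sR$ in curves $\gamma,\gamma'\in X$ with $|\gamma|\ge|u|$ and
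$|\gamma'|\ge|u'|$. These extend each lift $P$ of $u$ to a lift $\ell_P$ of $\gamma$, and each lift $Q$ of $u'$
to a lift $\ell'_Q$ of $\gamma'$, equivariantly.

Fix $P$. Consider the lifts $Q$ that cross $P$, the lift with the same last edge as $P$, and the lift with the
same first edge as $P$. These are $\cro(u,u')+2$ distinct lifts, and all of them weakly cross $P$. Apply
Lemma~\ref{lem:end} to $u,u'$ and to their reverses. It shows that every strict comparison at an end of
$P\cap Q$ survives the extension. For the last two lifts there is a tie at one end, and our choice of turns
breaks it so as to produce a crossing. So in every case $\ell_P$ crosses $\ell'_Q$, with overlap exactly
$P\cap Q$. In particular $\gamma\ne\gamma'$.

These crossing pairs lie in distinct orbits. Suppose that $h\in\pi$ preserves $\ell_P$ and takes
$\ell'_{Q_1}$ to $\ell'_{Q_2}$. Then $h$ takes an edge of $P$ to an edge of $P$, and it translates $\ell_P$
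through a multiple of $|\gamma|\ge|u|$. So $h=1$. Now $\ell'_{Q_1}=\ell'_{Q_2}$, and $Q_1,Q_2$ share an edge.
The element taking $Q_1$ to $Q_2$ translates this line through a multiple of $|\gamma'|\ge|u'|$, so it is
trivial too.

Hence $\cro(u,u')+2\le i(\gamma,\gamma')\le k$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:marked}}
If $|X|$ exceeds the stated bound, Lemmas~\ref{lem:W} and \ref{lem:strong} give a non-zero $c\in W$ with
$\mu_c(\sL u\sL)=0$ for every strong word $u$. Let $\gamma$ be a shortest curve in the support of $c$, and let
$e$ be the edge that the hypothesis provides for $\gamma$. Let $z$ be a word of length $|\gamma|+1$, read along
$\gamma$, that begins and ends with the same traversal of $e$.

The word $z$ traverses $e$ once more often than $\gamma$ does. If $z$ occurred in a curve $\delta\in X$ with
$|\delta|>|\gamma|$, it would fit into one period of $\delta$, contrary to the choice of $e$. If it occurs in a
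curve of length $|\gamma|$, that curve is $\gamma$. So $\mu_c(z)\ne0$.

Take a shortest word on which $\mu_c$ is non-zero. Since $c\in W$, it has the form $aub$, and
$|u|\le|\gamma|-1$. By minimality and \eqref{eq:marg},
\[
\mu_c(\sL u\sL)=-\mu_c(\sL u\sR)=-\mu_c(\sR u\sL)=\mu_c(\sR u\sR)\neq0 .
\]
So each of the four words occurs in a curve of the support of $c$, and all such curves are longer than $u$.
Thus $u$ is strong, which contradicts the choice of $c$. \eop

\subsection{Proof of Theorem \ref{thm:k}}
Regard boundary components as punctures, and put the $k$-system $X$ in minimal position. Let $C\subset X$ be a
maximal set of pairwise disjoint curves, so that $|C|\le\frac32|\chi|$. Remove one point from each
$\alpha\in C$, away from the other curves. The resulting surface $S$ has $\nu\le\frac52|\chi|$, and
$X\setminus C$ is a $k$-system on it.

The curves of $C$ have become disjoint essential arcs. Extend them to an ideal triangulation of $S$, and let
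$e_\alpha$ be the edge of $\Theta$ dual to $\alpha$. A curve $\gamma\in X\setminus C$ traverses $e_\alpha$ at
most $k$ times. It traverses $e_\alpha$ at least once if $i(\gamma,\alpha)>0$ on the original surface, and by
maximality this happens for some $\alpha$.

For every $\alpha$ at once, remove from $X\setminus C$ the curves that traverse $e_\alpha$ the largest number
of times, provided this number is positive. The set of removed curves satisfies the hypothesis of
Proposition~\ref{prop:marked}. Among the remaining curves, each positive maximum has dropped by at least one.
So $k$ rounds exhaust $X\setminus C$, and
\[
|X|\le \tfrac32|\chi|+k\bigl(3\nu+1+36\nu^2(19\nu)^{k-1}\bigr)\le k(19\nu)^{k+1}\le k(48|\chi|)^{k+1}.
\]
\eop

\section{Upper bounds from twisted homology}\label{sec:one}
Now let $X$ be a $1$-system on a closed oriented surface $\Sigma$ of genus $g\ge2$. Remove a point that lies on
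none of the curves to get a surface $S$ with $\nu=2g-1$, and use the notation of Section~\ref{sec:words}.

Let $A(\gamma,\delta)\in\{0,\pm1\}$ be the algebraic intersection number. It is $+1$ when $\delta$ crosses
$\gamma$ from right to left. Since $X$ is a $1$-system, the matrix of geometric intersection numbers, on
$\Sigma$ or on $S$, is the entrywise square $I=A\circ A$.

If $\gamma$ and $\delta$ intersect, they have exactly one orbit of crossing lifts. Put $M(\gamma,\delta)=+1$ if
these oriented lifts run through their overlap in the same direction, and $M(\gamma,\delta)=-1$ otherwise. All
other entries of $M$ are zero. We regard the symmetric matrices $I$ and $M$ as quadratic forms. The upper bound
of Theorem~\ref{thm:one} comes from two estimates on the signature of $M$.

\begin{prop}\label{prop:neg}
A subspace of $W$ on which $M$ is negative semidefinite has dimension at most $2g(3g-2)$.
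\end{prop}

\begin{prop}\label{prop:pos}
A subspace of $W$ on which $M$ is positive definite has dimension at most $(g-1)(2g-1)+g^2$.
\end{prop}

\subsection{A degenerate hyperbolic structure}
Let $F=\R((\eps))$, with its valuation $\val$ and its valuation ring $\mathcal O=\R[[\eps]]$. We order $F$ by
the sign of the leading coefficient.

Take a projective line $\mathbb P$ over $F$, with a projective coordinate $z_e$ for each directed edge $e$ of
$T$. Let $e_\sL$ and $e_\sR$ be the edges that follow $e$ after a left and a right turn. The coordinates are
related by
\[
z_{\bar e}=1+\frac1{\eps(1-z_e)},\qquad z_{e'}=\frac{z_e-1}{z_e}\quad\text{for }e'=\overline{e_\sL}.
\]
The first rule has order two. The second has order three, as does the rotation $e\mapsto e'$ about the head of
$e$. Since $T$ is a tree, the rules are consistent. They define an action of $\pi$ on $\mathbb P$ by projective
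transformations, and they imply
\[
z_e=f_\sL(z_{e_\sL})=f_\sR(z_{e_\sR}),\qquad f_\sL(z)=\eps(z-1),\quad f_\sR(z)=\frac1{1-\eps(z-1)} .
\]
Both maps send $\mathcal O$ into itself and satisfy
\begin{equation}\label{eq:contract}
f(z)-f(z')=\eps(z-z')(1+\eps p),\qquad p\in\R[z,z'][[\eps]] .
\end{equation}

Composing these contractions along a ray assigns a point of $\mathbb P$ to each end of $T$, equivariantly. For
an end that lies ahead of $e$, the coordinate $z_e$ belongs to $\mathcal O$. Its constant term is $0$ or $1$
according as the first turn is $\sL$ or $\sR$, and its class modulo $\eps^{d+1}$ depends only on the first
$d+1$ turns. In particular, distinct ends give distinct points.

For a directed line $\ell$, let $H_\ell\in\sltwo(F)$ have eigenvalue $+1$ on the forward end of $\ell$ and
$-1$ on the backward end. If $\ell$ is a lift of $\gamma$, then $H_\ell$ is a parallel section along $\gamma$
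of the local system $\sltwo(F)$. It defines a class $Z_\gamma\in\HH_1(S;\sltwo(F))$.

A non-trivial element of $\pi$ with axis $\ell$ acts on $\mathbb P$ with a multiplier of non-zero valuation, by
\eqref{eq:contract}. So it fixes only the multiples of $H_\ell$. Hence $\sltwo(F)$ has no invariants. It is
self-dual, so $\HH_0(S;\sltwo(F))=0$ and $\dim\HH_1(S;\sltwo(F))=3\nu=6g-3$.

The form $\frac12\tr(HH')$ on the coefficients gives an intersection pairing $\Omega$ on this space, as in
\cite{Go}. It is alternating, so its rank is at most $6g-4$. Put $G(\gamma,\delta)=\Omega(Z_\gamma,Z_\delta)$.
Computing at the unique intersection point, we get
\[
G(\gamma,\delta)=A(\gamma,\delta)\cdot\tfrac12\tr(H_\ell H_{\ell'})
\]
when $\gamma,\delta$ intersect, where $\ell,\ell'$ are crossing oriented lifts.

To evaluate the trace, let $\ell,\ell'$ be crossing lines, both directed along their overlap $u$. Let
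$m=|u|$, and let $e_1$ and $e_m$ be the first and last edges of $u$. Write $x,x'$ for the
$z_{e_m}$-coordinates of the forward ends, and $y,y'$ for the $z_{\bar e_1}$-coordinates of the backward ends.
If $Y,Y'$ are the $z_{e_m}$-coordinates of the backward ends, then multiplying out the two matrices gives
\[
\tfrac12\tr(H_\ell H_{\ell'})=1-2r,\qquad
r=\frac{(x-x')(Y-Y')}{(x-Y)(x'-Y')}=\frac{(x-x')(s-s')}{(1+s(x-1))(1+s'(x'-1))},
\]
where $s=1/(1-Y)$ and $s'=1/(1-Y')$. Now $s$ is $f_\sL$ applied to the $z_{\bar e_m}$-coordinate of the backward
end. So $s\in\eps\mathcal O$, and $s$ is obtained from $y$ by a composition of $m$ of the maps $f_\sL,f_\sR$
that depends only on $u$. The same composition takes $y'$ to $s'$. By \eqref{eq:contract},
\begin{equation}\label{eq:r}
r=\eps^{m}(x-x')(y-y')(1+\eps p_u),\qquad p_u\in\R[x,y,x',y'][[\eps]].
\end{equation}
Reversing a line changes the sign of $H_\ell$. We conclude that
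\begin{equation}\label{eq:AG}
A\circ G=M-2K,
\end{equation}
where $K(\gamma,\delta)=M(\gamma,\delta)\,r$ for intersecting curves, and the other entries of $K$ are zero.

\begin{lemma}\label{lem:K}
The form $K$ is positive definite on $W\otimes F$.
\end{lemma}
\begin{proof}
Let $c\in W\otimes F$ be non-zero, and put
\[
v=\min_w\Bigl(\val\mu_c(w)+\tfrac12(|w|-2)\Bigr).
\]
The minimum exists because $\mu_c\ne0$ and its valuations are bounded below. It is attained at a word with at
least three edges.

Each intersecting pair of curves has one overlap, which can be directed in two ways. In a crossing pair of
lines, one shows $\sL$ at both ends of the overlap and the other shows $\sR$ at both ends. Therefore
\[
K(c)=\sum_u\ \sum_{\ell\supset\sL u\sL}\ \sum_{\ell'\supset\sR u\sR}c(\ell)\,c(\ell')\,r(\ell,\ell').
\]
Here $u$ runs over all words, and $\ell,\ell'$ run over the directed lifts of curves of $X$ that pass forward
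through a fixed lift of $u$ with the indicated turns. The sum is finite.

Fix $u$, with $|u|=m$. Consider a sum $\sum c(\ell)\,x^iy^j$ over the lines $\ell\supset\sL u\sL$, and expand
$x^i$ and $y^j$ in powers of $\eps$. The real coefficient of $\eps^d$ in $x^i$ depends only on the first $d+1$
turns beyond $u$, and likewise for $y^j$. So the part of the sum with degrees $(d,d')$ is $\eps^{d+d'}$ times a
real combination of values $\mu_c(w)$ with $|w|=m+2+d+d'$. Its valuation is at least
\[
v-\tfrac m2+\tfrac12(d+d').
\]
Thus the sum has valuation at least $v-\frac m2$, and replacing $x,y$ by their constant terms $0,0$ changes it
only by terms of larger valuation. The same holds for $\ell'$, with constant terms $1,1$.

Expand \eqref{eq:r} into monomials and apply these estimates. The contribution of $u$ to $K(c)$ is
\[
\eps^m\mu_c(\sL u\sL)\,\mu_c(\sR u\sR)+(\text{terms of valuation}>2v).
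\]
The values of $\mu_c$ on words with $m+1$ edges have valuation greater than $v-\frac m2$. So \eqref{eq:marg}
shows that
\[
\mu_c(\sL u\sL)\equiv-\mu_c(\sL u\sR)\equiv-\mu_c(\sR u\sL)\equiv\mu_c(\sR u\sR)
\]
modulo terms of valuation greater than $v-\frac m2$. Hence
\[
K(c)=\sum_u\eps^{|u|}\mu_c(\sL u\sL)^2+(\text{terms of valuation}>2v).
\]
Every summand is non-negative, and by the definition of $v$ at least one has valuation $2v$. So $K(c)>0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:neg}}
Let $M$ be negative semidefinite on $W_-\subset W$. By \eqref{eq:AG} and Lemma~\ref{lem:K}, the form
$A\circ G$ is negative definite on $W_-\otimes F$. This form is pulled back, under the map
\[
c\longmapsto\sum_\gamma c_\gamma\,[\gamma]\otimes Z_\gamma\in\HH_1(\Sigma;F)\otimes\HH_1(S;\sltwo(F)),
\]
from the tensor product of the two intersection pairings. Modulo its radical, the target has dimension at most
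$2g(6g-4)$. A Lagrangian of $\HH_1(\Sigma;F)$, tensored with the second factor, gives a totally isotropic
subspace of half the dimension of this quotient. A definite subspace injects into the quotient and meets the
isotropic subspace trivially. So $\dim W_-\le 2g(3g-2)$. \eop

\subsection{A trace formula}
A separating curve of $X$ meets no other curve of $X$, so it contributes nothing to $M$. In this subsection we
discard the separating curves, and consider real vectors $c$ with $\sum c_\gamma[\gamma]=0$ in
$\HH_1(\Sigma;\R)$.

Choose a flat real line bundle $\mathcal E$ on $\Sigma$ whose holonomy $t_\gamma$ along each remaining curve
is different from $1$. The exponential of a generic class in $\HH^1(\Sigma;\R)$ will do. Then
$\HH^0(\Sigma;\mathcal E)=\HH^2(\Sigma;\mathcal E)=0$ and $\dim\HH^1(\Sigma;\mathcal E)=2g-2$. Put
$\xi_\gamma=(1+t_\gamma)/(1-t_\gamma)$, and write $\xi c$ for the vector $(\xi_\gamma c_\gamma)$.

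\begin{lemma}\label{lem:trace}
There are endomorphisms $\Phi_c$ of $\HH^1(\Sigma;\mathcal E)$, depending linearly on $c$, such that
\[
M(c)\le 4\tr(\Phi_c^2)+I(\xi c).
\]
\end{lemma}
\begin{proof}
We first position the curves. Take geodesic representatives for a complete hyperbolic metric on $S$, perturbed
into general position. In each ideal triangle, redraw the chords without changing their endpoints or which
pairs cross. Do this so that all crossings lie in thin collars of the sides, and outside the collars the chords
are disjoint arcs cutting off corners.

The curves are now transverse to a singular foliation of $\Sigma$ whose leaves run parallel to the sides of the
triangles. It has a singularity $p$ of index $-\frac12$ in each triangle, and a radial singularity of index $1$
at the puncture. At their intersection point, $\gamma$ and $\delta$ cross the leaves in the same direction
exactly when $M(\gamma,\delta)=+1$.

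Since $\sum c_\gamma[\gamma]=0$, there is a unique locally constant function $\psi$ on the complement of the
curves that vanishes at the puncture and jumps by $c_\gamma$ from the right of $\gamma$ to its left. It depends
linearly on $c$.

\emph{The endomorphism.} Choose a cell structure on $\Sigma$ in which each curve is the core of an annulus made
of a cyclic row of squares. Two annuli should meet in one square if their curves intersect, and be disjoint
otherwise. The edges that cross $\gamma$ are its \emph{rungs}, and we direct them from right to left. Let
$\gamma^+$ be the left boundary of the annulus. For a cell $\sigma$, let $\psi(\sigma)$ be the value of $\psi$
on the part of $\sigma$ that lies to the right of every curve meeting $\sigma$.

On cellular cochains with coefficients in $\mathcal E$, let $D$ be multiplication by $\psi(\sigma)$. Let
$\omega$ be a $1$-cochain. Since $t_\gamma\ne1$, there is a unique $0$-cochain $\phi$ on $\gamma^+$ with
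$d\phi=\omega|_{\gamma^+}$. Define $B_\gamma\omega$ on each rung of $\gamma$ to be the value of $\phi$ at its
head, and to be zero on all other edges. Put $B=\sum c_\gamma B_\gamma$, and let $B$ vanish in degrees $0$ and $2$.

Then $D+B$ commutes with $d$. Indeed, for a $0$-cochain $f$, the cochain $dDf-Ddf$ is supported on the rungs.
On a rung of $\gamma$ it equals $c_\gamma$ times the value of $f$ at the head, and so does $Bdf$. For a
$1$-cochain $\omega$ and a $2$-cell $\sigma$, the value of $dD\omega-Dd\omega$ on $\sigma$ has one term for
each curve $\gamma$ that meets $\sigma$. This term is $c_\gamma$ times the value of $\omega$ on the side
$\sigma\cap\gamma^+$, with its boundary orientation. It cancels the value of $c_\gamma\,dB_\gamma\omega$.

Let $\Phi_c$ be the map induced by $D+B$ on $\HH^1$. No rung of $\gamma$ lies in $\gamma^+$, so $B$ has zero
diagonal. The Hopf trace formula for $(D+B)^2$ therefore gives
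\begin{equation}\label{eq:hopf}
\tr(\Phi_c^2)=\tr(B^2)-E,\qquad E=\sum_\sigma(-1)^{\dim\sigma}\psi(\sigma)^2 .
\end{equation}

\emph{The term $\tr(B^2)$.} A contribution to $\tr(B_\gamma B_\delta)$ needs a rung of $\gamma$ in $\delta^+$
and a rung of $\delta$ in $\gamma^+$. So the trace vanishes unless the curves intersect, and then it has exactly
one term. Suppose that $A(\gamma,\delta)=+1$. The two rungs have the same head $q$. The first is the edge of
$\delta^+$ that arrives at $q$, and the second is the reverse of the edge of $\gamma^+$ that leaves $q$.

Let $\omega$ be the unit cochain on one of these rungs. Going once around the boundary circle, the equation
$d\phi=\omega$ becomes $t_\delta\phi(q)+1=\phi(q)$ in the first case, and $t_\gamma(\phi(q)-1)=\phi(q)$ in the
second. The solutions are $(1+\xi_\delta)/2$ and $(1-\xi_\gamma)/2$, and the trace is their product. So for
all pairs,
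\[
4\tr(B_\gamma B_\delta)=I(\gamma,\delta)(1-\xi_\gamma\xi_\delta)+A(\gamma,\delta)(\xi_\delta-\xi_\gamma).
\]
Multiply by $c_\gamma c_\delta$ and sum. The last term drops out because $\sum c_\gamma[\gamma]=0$, and we get
\begin{equation}\label{eq:B}
4\tr(B^2)=I(c)-I(\xi c).
\end{equation}

\emph{The term $E$.} The cells inside a complementary region $R$ of the curves contribute
$\chi(R)\psi(R)^2$. The rungs and squares along an arc between consecutive crossings contribute minus the square
of the value of $\psi$ to its right. We share this equally between the two ends of the arc. The annulus of a
curve with no crossings contributes zero.

At a crossing of $\gamma$ and $\delta$, put $a=c_\gamma$ and $b=c_\delta$. The values of $\psi$ in the four
corners are $\psi_0$, $\psi_0+a$, $\psi_0+b$ and $\psi_0+a+b$. The crossing square and the four half-arcs
together contribute
\[
\psi_0^2-\tfrac12\bigl(2\psi_0^2+(\psi_0+a)^2+(\psi_0+b)^2\bigr)=-\tfrac12\bigl((\psi_0+a)^2+(\psi_0+b)^2\bigr).
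\]

Call a corner a \emph{cusp} if the leaf through the crossing does not enter it. By the Poincar\'e--Hopf theorem,
$\chi(R)$ is the sum of the indices of the singularities in $R$ plus half the number of cusps of $R$. We charge
the cusp terms to the crossings. If $M(\gamma,\delta)=+1$, the two cusps carry the values $\psi_0+a$ and
$\psi_0+b$, and the total charged to the crossing is $0$. If $M(\gamma,\delta)=-1$, they carry $\psi_0$ and
$\psi_0+a+b$, and the total is $ab$. Since $\psi$ vanishes at the puncture,
\begin{equation}\label{eq:E}
E=-\tfrac12\sum_p\psi(p)^2+\tfrac14\bigl(I(c)-M(c)\bigr).
\end{equation}

Combining \eqref{eq:hopf}, \eqref{eq:B} and \eqref{eq:E}, we obtain
\[
M(c)+2\sum_p\psi(p)^2=4\tr(\Phi_c^2)+I(\xi c).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:pos}}
Let $M$ be positive definite on $W_+\subset W$. Deleting the coordinates of the separating curves changes
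neither $M(c)$ nor the class $\sum c_\gamma[\gamma]=0$ in $\HH_1(\Sigma;\R)$. In particular, this deletion is
injective on $W_+$. By Lemma~\ref{lem:trace}, the form $4\tr(\Phi_c^2)+I(\xi c)$ is positive definite on the
image. So $\dim W_+$ is at most the sum of the positive indices of its two summands.

The form $\tr(\Phi^2)$ on real square matrices of size $2g-2$ is positive on symmetric matrices and negative on
antisymmetric ones. Its positive index is $(g-1)(2g-1)$.

The form $I=A\circ A$ is pulled back, by $c\mapsto\sum c_\gamma[\gamma]\otimes[\gamma]$, from the tensor square
of the intersection form on the symmetric tensors over $\HH_1(\Sigma;\R)$. Take a symplectic basis $a_i,b_i$.
The symmetric products $a_ia_j$ and $b_ib_j$ span a split subspace of dimension $g(g+1)$. Its orthogonal
complement is spanned by the products $a_ib_j$. There the form is a negative multiple of $\tr(\Phi^2)$ on
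$g\times g$ matrices, with positive index $g(g-1)/2$. The total positive index is $g^2$. \eop

\subsection{Proof of the upper bound from Theorem \ref{thm:one}}
Split $W$ into a subspace on which $M$ is negative semidefinite and one on which it is positive definite. By
Lemma~\ref{lem:W} and Propositions~\ref{prop:neg} and \ref{prop:pos},
\[
|X|\le(6g-2)+2g(3g-2)+(g-1)(2g-1)+g^2=9g^2-g-1 .
\]
\eop

\section{Lower bounds}\label{sec:lower}
Let $g\ge3$. We construct a $1$-system of $4g^2-3$ curves in genus $g$.

\subsection{The surface and the curves}
We start with a triangulation $\Delta$ of the real projective plane by straight segments, with $g$ vertices of
which no three are collinear. The lines through three non-collinear points give a triangulation with six edges.
Add the other vertices one at a time, each in general position inside a triangle, and join it to the three
corners. The result has $3g-3$ edges and no loops.

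Lift the vertices to antipodal pairs $\pm p_1,\dots,\pm p_g$ on the round sphere, and remove small equal round
discs centred at these points. For each $j$, attach a tube $(\R/2\pi\Z)\times[0,1]$ to the two circles around
$p_j$ and $-p_j$. Glue $(\theta,0)$ and $(\theta,1)$ to the points of longitude $\theta$ about the axis through
$\pm p_j$. This gives a closed orientable surface of genus $g$. An arc $s\mapsto(\theta+2\pi\tau s,s)$ in a tube
is said to have \emph{twist} $\tau$.

We use three kinds of curves. The discs are taken so small that each spherical arc below meets only the discs
at its own ends.

\begin{itemize}
\item \emph{Cores.} These are the core curves $\alpha_1,\dots,\alpha_g$ of the tubes.

\item \emph{Meridian curves.} The $2g-2$ points $\pm p_i$ with $i\neq j$ have distinct longitudes about the
$j$th axis. These cut the circle of longitudes into $2g-2$ open gaps. In each gap choose two different
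longitudes, and take the corresponding half great circles from $p_j$ to $-p_j$. Close up one of them through the
$j$th tube with twist $0$, and the other with twist $1$. Over all $j$, this gives $4g(g-1)$ curves.

\item \emph{Edge curves.} An edge of $\Delta$ between the $i$th and $j$th vertices lifts to two antipodal arcs.
One of them ends at $p_j$ with some longitude $\theta$, and the other ends at $-p_j$ with longitude
$\theta+\pi$. Join these ends through the $j$th tube with twist $\frac12$, and do the same in the $i$th tube.
This gives $3g-3$ simple closed curves.
\end{itemize}
The total is $g+4g(g-1)+3g-3=4g^2-3$.

\subsection{Proof of the lower bound in Theorem \ref{thm:one}}
The arcs in a tube have distinct endpoints, and their twists differ by at most $1$. So two of them meet at most
once. They are disjoint if the twists are equal, and they meet exactly once if the twists are $0$ and $1$.

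An open half great circle projects injectively into a projective line, which passes through exactly one vertex
of $\Delta$. We can now check every pair of curves.
\begin{itemize}
\item A core meets each curve that passes through its tube once, and meets no other curve.
\item Two meridian curves with the same axis are disjoint on the sphere and share one tube.
\item Two meridian curves with different axes share no tube. They lie over distinct projective lines, so they
meet at most once on the sphere.
\item Consider a meridian curve with axis $l$ and an edge curve with ends $i,j$. If $l\notin\{i,j\}$, they share
no tube and meet at most once on the sphere. If $l\in\{i,j\}$, they are disjoint on the sphere and share one tube.
\item Two edge curves are disjoint on the sphere, and they have equal twists in any tube they share.
\end{itemize}
So any two of the curves meet at most once.

It remains to show that the curves are essential and pairwise non-isotopic. We show that their
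$\Z/2\Z$-homology classes are non-zero and distinct. The cores are linearly independent, since a meridian curve
with axis $j$ meets $\alpha_j$ once and misses the other cores. Every other curve meets some core once, and so
is non-zero. Curves that pass through different sets of tubes are distinguished by the cores. Three cases remain.

Meridian curves with the same axis and different twists meet once, so their classes differ.

Meridian curves with the same axis and the same twist come from different gaps. One of the two open lunes
between them has angle at most $\pi$. It contains at least one removed disc, and no antipodal pair of discs.
This lune, together with a strip in the tube, shows that the two classes differ by a non-empty sum of distinct
cores.

Finally, two edges of $\Delta$ have the same ends only if they are the two segments of one of the first three
lines. A meridian curve whose axis is the remaining one of the first three vertices meets one of the two edge
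curves once and misses the other. \eop

\medskip
The same count would give $13$ in genus two, where the triangulation is not available and the true value is
$12$. In higher genus we have not been able to improve on the construction.

\begin{question}
Is $N(1,g)=4g^2-3$ for all $g\ge 3$? Is it at least true that $N(1,g)=(4+o(1))g^2$?
\end{question}

\end{document}
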